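\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\bs}{\mathbf s}
\newcommand{\dd}{\mathsf d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{A determinant to resum intersection numbers on
$\overline{\mathcal M}_{g,n}$ and correlation functions in NCQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grosse, Hock and Wulkenhaar proved the identity of formal power series
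$\exp(\sum_{g\ge2}N^{2-2g}F_g(t))=\exp((-\Delta_t+F_2(t))/N^2)1$ for the generating
functions $F_g$ of intersection numbers, and asked whether the sum over the genus is
Borel summable for $t_l<0$. We evaluate this series as a determinant built from the
Airy kernel and obtain a convergent formula for its Borel transform. Summability
follows from a condition on three steepest descent paths. For finitely many $t_l$ the
condition is necessary and sufficient for the free energy together with its
derivatives, and the series is resurgent. The answer to the question is negative in
general, and positive for the $\Phi^3$-matricial QFT model with imaginary coupling.
The same method proves resurgence of the Weil--Petersson series and Borel summability
of topological recursion for saddle-free quadratic differentials of any genus.
\end{abstract}

\section{Advertisement}

This paper turns the formal identity of \cite[Theorem 1.1]{GHW} into an analytic one.
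With $T_0=1-t_0\neq0$, let
\[
F_g(t)=\sum_{(k)}\frac{\langle\tau_2^{k_2}\tau_3^{k_3}\cdots\rangle_g}
{T_0^{2g-2+\sum_ik_i}}\prod_{i\ge2}\frac{t_i^{k_i}}{k_i!},\qquad
F=\sum_{g\ge2}N^{2-2g}F_g,\qquad Z=e^F .
\]
That theorem says $Z=\exp((-\Delta_t+F_2)/N^2)1$ for an explicit Laplacian
$\Delta_t$. Put $\varrho_0=T_0$, $\varrho_l=-t_{l+1}/(2l+1)!!$ for $l\geq1$, and
\[
y(z)=\sum_{l\ge0}\varrho_lz^{2l+1},\qquad \theta(z)=\int_0^zw\,y(w)\,dw .
\]
Let $f$ be an odd power series with $\theta(f(\zeta))=\zeta^3/3$.

Suppose that $y$ is holomorphic on a domain $U=-U\ni0$. For small $s$ the equation
$2\theta(z)=s$ has three small solutions $z_0(s),z_1(s),z_2(s)$. Continue them as $s$
moves outwards along a ray, and call the three resulting paths \emph{prongs}. Let
$\Omega$ be the set of all $s$ that are reached before a prong runs into a zero of
$y$ or leaves $U$. It is open, star-shaped and symmetric.

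A hat denotes the Borel transform $1\mapsto0$, $N^{-k}\mapsto s^{k-1}/(k-1)!$. A series
is \emph{Borel summable in direction $\varphi$} if its Borel transform converges near
$0$ and extends holomorphically, with at most exponential growth, to a half-strip
around $e^{i\varphi}\R_+$ (see \cite{Sok}).

\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] For arbitrary $t$, as formal power series in $1/N$,
\begin{equation}\label{boxed}
\boxed{\ \exp\Big(\frac{-\Delta_t+F_2(t)}{N^2}\Big)1=\det(1+AG),\quad
G(\zeta,\eta)=\frac{\sqrt{f'(\zeta)f'(\eta)}}{f(\zeta)+f(\eta)}-\frac1{\zeta+\eta}\ }
\end{equation}
where $A$ is the $t$-independent matrix \eqref{K} and the determinant is \eqref{det}.
\item[(b)] If $y$ is holomorphic on $U$, then $\hat F$ and $\hat Z$ are holomorphic on
$\Omega$. They are given there by the convergent series \eqref{borel}.
\item[(c)] If $\Omega$ contains a strip around the line $e^{i\varphi}\R$, then $F$, $Z$
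and all derivatives of $F$ in $t_2,t_3,\dots$ are Borel summable in direction
$\varphi$. The Laplace integral for $Z$ converges on the whole half-plane
$\Re(e^{i\varphi}N)>0$.
\item[(d)] Let only finitely many $t_l$ be non-zero. Then $F$ and all
$\partial F/\partial t_l$, $l\ge2$, are Borel summable in direction $\varphi$ if and
only if no prong in that direction runs into a zero of $y$. Moreover $\hat F$ and
$\hat Z$ are endlessly continuable, with singularities only at integer combinations of
the critical values of $2\theta$.
\end{enumerate}
\end{theorem}

No growth condition on $y$ is needed in (c). Endless continuability is spelled out in
Theorem~\ref{endless}. The first two parts of the following corollary answer the third
question in \cite[Section 1]{GHW}.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] There are $t$ with $T_0=1$, $y$ entire and $t_l<0$ for all $l\ge2$ for which
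$F$ is not Borel summable along the real axis.
\item[(b)] Let $\varrho_0>0$ and $\varrho_l=\int e^{-2l-3}\,d\mathsf m(e)<\infty$ for
$l\ge1$, where $\mathsf m$ is a positive measure on $[e_1,\infty)$ with an isolated atom
at $e_1>0$. This is the form of the moments in the $\Phi^3_D$-model with imaginary
coupling. Then $F$, $Z$ and the correlation functions at the points of the spectrum are
Borel summable along the real axis.
\item[(c)] For the Weil--Petersson volumes $F_g=V_{g,0}$, the series $F$ is Borel
summable in every non-real direction, and $\hat F$ continues along every path in
$\C\setminus(4\pi^2)^{-1}\Z$ that starts near $0$.
\end{enumerate}
\end{corollary}

We also find the large genus asymptotics of $F_g(t)$, including the constant
(Corollary~\ref{largeg}), and extend the summability theorem to spectral curves of
arbitrary genus (Theorem~\ref{quad}).

\section{Introduction}

The $F_g$ are the free energies of the Kontsevich model \cite{Wit,Kon,IZ} and of
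topological recursion on the curve $(z^2/2,y(z))$ \cite{Eyn16}. By \cite{GHW} they also
determine the non-planar sector of the renormalised $\Phi^3_D$-matricial QFT model.
There the resummation in the genus was left open.

Eynard \cite{Eyn19} proved a factorial bound on $F_g$. Borot, Eynard and Giacchetto
\cite{BEG} improved it to $C^g(2g)!$ for all regular spectral curves, with a constant
that is not optimal. This makes $\hat F$ holomorphic near $0$. More is known for special
curves. The case in which only $t_2$ is non-zero is Painlev\'e~I \cite{Kap,AMNO}. Curves
of hypergeometric type have explicit free energies \cite{IK}. Alameddine, Laub and
Marchal \cite{ALM} recently summed topological recursion on the genus zero curves of the
six Painlev\'e equations. For polynomial $y$ the string equation is an ordinary
differential equation, and general theorems \cite{Nik} give summability under conditions
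on trajectories in the time variable. Wang et al.\ \cite{W} determined the large genus
asymptotics of Weil--Petersson volumes with the constant, without proving resurgence.

For general curves, the role of the zeros of $y$ was predicted by instanton calculus
\cite{MSW,KRSST}. Resurgence is an assumption in \cite{EGGLS} and is expected in
\cite{KS,IM}. We know of no earlier proof of summability for general $t$, or of endless
continuability for all polynomial $y$.

We borrow several ideas. Tau functions are determinants of pairs of operators (see
\cite{CW}), and \eqref{boxed} is an instance of the convolution of KP tau functions
studied in \cite{ABDKS}. The Stokes behaviour of Airy functions was inserted into
determinantal formulae for intersection numbers in \cite{EGGGL}. The theta function in
section~\ref{sec:TR} is that of the non-perturbative partition function \cite{EM}. The
appendix builds on the deformation of simplices in \cite{Sau,KaS}.

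Section~\ref{sec:previous} recalls the facts we use. In section~\ref{sec:det} we prove
\eqref{boxed} and represent $A$ by a finite measure. Section~\ref{sec:resum} contains the
analysis, in which Koebe's theorem takes the place of growth conditions. The Lemmas for
endless continuation are proved in Appendix~\ref{app}.

\section{Summary of previous results}\label{sec:previous}

\subsection{Setup}

Replacing $\theta(z)$ by $\theta(cz)$ multiplies $\varrho_l$ by $c^{2l+3}$ and changes
neither $F_g$, $G$ nor $\Omega$. So we may assume $T_0=1$ and $f=\zeta+O(\zeta^3)$.
Multiplying $y$ by $c$ multiplies $F_g$ by $c^{2-2g}$, so it suffices to treat
$\varphi=0$.

For $\xi(z)=\sum_{k\ge1}x_kz^k$ the Kontsevich--Witten tau function is
\[
\tau(\xi)=\exp\sum_{g,n}\frac{N^{2-2g-n}}{n!}\sum_{k_1,\dots,k_n}
\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g\prod_i(2k_i+1)!!\,x_{2k_i+1}.
\]
With $\partial_k=\partial/\partial x_k$ it satisfies \cite{Kon,DVV}
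\begin{equation}\label{vir}
L_m\tau=N\partial_{m+3}\tau,\qquad
L_m=\sum_{k\ge1}kx_k\partial_{k+m}+\frac12\sum_{k=1}^{m-1}\partial_k\partial_{m-k},
\qquad m=2,4,\dots
\end{equation}
By definition $Z=\tau(N(z^3/3-\theta))$. For odd $\xi_1,\dots,\xi_n$ put
\[
W_n(\xi_1,\dots,\xi_n)=\partial_{\epsilon_1}\cdots\partial_{\epsilon_n}
\log\tau\Big(\sum_i\epsilon_i\xi_i+N(z^3/3-\theta)\Big)\Big|_{\epsilon=0},\qquad W_0=F.
\]
The choice $\xi_i=z^{2l_i+1}/(2l_i+1)!!$ with $l_i\ge2$ gives
$N^{-n}\partial_{t_{l_1}}\cdots\partial_{t_{l_n}}F$. The choice $\xi_i=z/(z_i^2-z^2)$
gives the genus expansion of the correlators of topological recursion \cite{Eyn16}. Up to
signs and powers of the coupling constant, these are the functions
$z_1\cdots z_n\mathcal G_g(z_1|\dots|z_n)$ of \cite[Section 4.4]{GHW}. We call an odd
rational function without poles in $U$ a \emph{source}.

\subsection{The Airy matrix}

Write $u(\zeta)=\frac23\zeta^3$ and
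\[
a(\zeta)=\sum_{k\ge0}\frac{(\frac16)_k(\frac56)_k}{k!\,(Nu(\zeta))^k},\qquad
b(\zeta)=\sum_{k\ge0}\frac{(-\frac16)_k(\frac76)_k}{k!\,(Nu(\zeta))^k}.
\]
Define $A_{mn}$ by
\begin{equation}\label{K}
\mathcal K(\zeta,\eta):=\frac{\zeta b(\zeta)a(\eta)-\eta b(\eta)a(\zeta)}{\zeta^2-\eta^2}
=\frac1{\zeta+\eta}+\sum_{m,n\ge0}\frac{A_{mn}}{\zeta^{m+1}\eta^{n+1}} .
\end{equation}
Then $A_{mn}$ is a multiple of $N^{-(m+n+1)/3}$ and vanishes unless $3\mid m+n+1$. For
example $A_{20}=A_{02}=\frac5{24N}$ and $A_{11}=\frac7{24N}$. By \cite{IZ,Zhou,BY}, the
coefficient in $\tau$ of the Schur function with Frobenius coordinates
$(m_1,\dots,m_r|n_1,\dots,n_r)$ is $\det(A_{m_in_l})$. (We have absorbed the usual signs
in $A$.)

View $A$ as the linear form $\zeta^m\eta^n\mapsto A_{mn}$. For a power series
$G(\zeta,\eta)$ put
\begin{equation}\label{det}
\det(1+AG)=\sum_{r\ge0}\frac1{r!}\big\langle A^{\otimes r},
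\det\big(G(\zeta_i,\eta_l)\big)_{i,l=1}^r\big\rangle ,
\end{equation}
where the $i$-th factor $A$ acts on $(\zeta_i,\eta_i)$. The logarithm is the same sum over
$r\geq1$ with $\frac1{r!}\det$ replaced by
$\frac{(-1)^{r-1}}r\prod_iG(\zeta_i,\eta_{i+1})$, indices modulo $r$. Let
\[
E_{f,\xi}(\zeta,\eta)=\frac{\sqrt{f'(\zeta)f'(\eta)}\;e^{\xi(f(\zeta))-\xi(-f(\eta))}}
{f(\zeta)+f(\eta)},\qquad G_{f,\xi}=E_{f,\xi}-\frac1{\zeta+\eta}.
\]
Since $f$ is odd, $G_{f,\xi}$ is a power series. The coefficients of
$G_{\mathrm{id},\xi}$ are the hook Schur functions \cite[I.3]{Mac}. By Giambelli's formula
the Schur expansion of $\tau$ therefore reads
\begin{equation}\label{tau}
\tau(\xi)=\det(1+AG_{\mathrm{id},\xi}).
\end{equation}

\section{A determinant for the stable partition function}\label{sec:det}

\subsection{Change of variables}

Theorem~\ref{main}(a) is the case $\xi=0$ of the following statement.

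\begin{proposition}\label{formal}
$\tau\big(\xi+N(z^3/3-\theta)\big)=\det(1+AG_{f,\xi})$.
\end{proposition}

\begin{proof}
We show that under $\delta f=f^{m+1}$, with $m\ge2$ even, both sides vary by $L_m$.

On the left, $\theta\circ f$ is fixed. Hence $\delta\theta=-z^{m+1}\theta'$. Writing
$\theta=\sum\theta_kz^k$, the variation is $N\sum_kk\theta_k\partial_{k+m}\tau$. By
\eqref{vir} at the shifted point, this is $L_m$ applied to the left side.

On the right, $\det G_{f,\xi}(\zeta_i,\eta_l)$ is a linear combination of minors of
$E_{f,\xi}$ with coefficients independent of $f$ and $\xi$. Consider one minor. List its
points $f(\zeta_i)$ and $-f(\eta_l)$ as $w_1,w_2,\dots$, with signs $\sigma_i=+1$ and $-1$
respectively. Put $p_k=\sum_i\sigma_iw_i^k$, so that $p_0=0$. By Cauchy's determinant the
minor is
\[
\pm\prod\sqrt{f'}\;\prod_{i<l}(w_i-w_l)^{\sigma_i\sigma_l}\;e^{\sum_kx_kp_k}.
\]
Its logarithmic variation is
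\[
\frac{m+1}2\sum_iw_i^m+\sum_{i<l}\sigma_i\sigma_l\frac{w_i^{m+1}-w_l^{m+1}}{w_i-w_l}
+\sum_kkx_kp_{k+m}=\frac12\sum_{k=0}^mp_kp_{m-k}+\sum_kkx_kp_{k+m}.
\]
This is the factor produced by $L_m$.

Now let $f_\epsilon(\zeta)=f(\epsilon\zeta)/\epsilon$. Then
$\partial_\epsilon f_\epsilon=\sum_mv_m\epsilon^{m-1}f_\epsilon^{m+1}$ for constants
$v_2,v_4,\dots$ So both sides, as power series in $\epsilon$, solve
$\partial_\epsilon X=\sum_mv_m\epsilon^{m-1}L_mX$. They agree at $\epsilon=0$ by
\eqref{tau}, hence identically.
\end{proof}

\subsection{An integral formula for the Airy matrix}

Let $N>0$ and $\omega=e^{2\pi i/3}$. Let $Y_\infty$ be the union of the three rays
$\omega^j\R_+$, oriented outwards, and let $Y$ be its part in the closed unit disc. In
this subsection $a$ and $b$ denote the functions
\[
a(\zeta)=\mathsf U_{1/3}(-Nu(\zeta)),\quad b(\zeta)=\mathsf U_{2/3}(-Nu(\zeta)),\qquad
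\mathsf U_\nu(x)=\sqrt{x/\pi}\,e^{x/2}K_\nu(x/2),
\]
with $K_\nu$ the modified Bessel function, and $\mathcal K$ is formed from them. They are
holomorphic off $Y_\infty$. Their expansions at $\infty$, valid up to the cuts, are the
series $a$ and $b$. Both $a$ and $\zeta b$ are bounded at $0$.

\begin{lemma}\label{moments}
For every polynomial $P$,
\begin{align}
\langle A,P\rangle={}&\frac1{2\pi}\int_{Y_\infty}e^{-Nu(p)}P(p,p)\,dp\notag\\
&+\frac1{4\pi^2}\iint_{Y_\infty^2}e^{-Nu(p)-Nu(q)}\mathcal K(-p,-q)P(p,q)\,dp\,dq .
\label{Aint}
\end{align}
\end{lemma}

\begin{proof}
The identity $K_\nu(e^{i\pi}x)+K_\nu(e^{-i\pi}x)=2\cos(\pi\nu)K_\nu(x)$ shows that
$\psi=a$ and $\psi=\zeta b$ have the jump (left minus right)
\begin{equation}\label{jump}
\psi_+(p)-\psi_-(p)=-i\,e^{-Nu(p)}\psi(-p),\qquad p\in Y_\infty .
\end{equation}
So do their combinations with even coefficients. It follows that
$\zeta b(\zeta)a(-\zeta)+\zeta b(-\zeta)a(\zeta)$ has no jumps, and by Liouville's theorem
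it equals $2\zeta$. Thus, for $\zeta\notin\pm Y_\infty$, the function
$\eta\mapsto\mathcal K(\zeta,\eta)-1/(\zeta+\eta)$ is holomorphic off $Y_\infty$.

For such a function, bounded at $0$, Cauchy's theorem expresses the coefficient of
$\eta^{-n-1}$ at $\infty$ as $-\frac1{2\pi i}\int_{Y_\infty}q^n\cdot(\text{jump})\,dq$.
Let $\psi_n(\zeta)$ be the coefficient of $\eta^{-n-1}$ in $\mathcal K(\zeta,\eta)$. Then
\[
\psi_n(\zeta)=(-\zeta)^n+\frac1{2\pi}\int_{Y_\infty}e^{-Nu(q)}\mathcal K(\zeta,-q)\,q^n\,dq .
\]
Both sides are holomorphic for $\zeta\notin Y_\infty$, so this holds there. Now $\psi_n$ is
a combination of $a$ and $\zeta b$ with even polynomial coefficients, and its coefficient
of $\zeta^{-m-1}$ is $A_{mn}$. The same use of \eqref{jump} gives
$A_{mn}=\frac1{2\pi}\int e^{-Nu(p)}\psi_n(-p)p^m\,dp$. Insert the formula for $\psi_n$.
Absolute convergence follows from the next proof.
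\end{proof}

\begin{proposition}\label{measure}
There is a finite complex measure $\mu'$ on $\{(p,q)\in Y^2:|p|^3+|q|^3\le1\}$ such that
\[
\langle A,P\rangle=\int_0^\infty d\rho\;e^{-Nu(\rho)}\int P(\rho p,\rho q)\,d\mu(p,q),
\qquad \mu=\frac1{2\pi}\sum_{j=0}^2\omega^j\delta_{(\omega^j,\omega^j)}+\mu' .
\]
\end{proposition}

\begin{proof}
Let $h_a(x)$ and $h_b(x)$ be the derivatives of ${}_2F_1(\frac16,\frac56;1;-x)$ and
${}_2F_1(-\frac16,\frac76;1;-x)$. They are $O(|x|^{-7/6})$ and $O(|x|^{-5/6})$ at $\infty$.
For $p\in Y_\infty$ and $u=u(p)$, the classical Laplace transform of these functions is
\[
a(-p)=1+\int_0^\infty e^{-N\sigma_a}h_a(\sigma_a/u)\,\frac{d\sigma_a}u,
\]
and likewise for $b$. Put $v=u(q)$. The first term of \eqref{Aint} consists of three
\emph{pieces}, one for each ray, with the variable $u$ and density $1/(4\pi p^2)$. The
second consists of $36$ pieces, given by two rays and a subset $J\subset\{a,b\}$. Their
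variables are $u$, $v$ and $(\sigma_c)_{c\in J}$, and their density is
\begin{equation}\label{k}
k=\frac{q\,a_ub_v-p\,a_vb_u}{16\pi^2p^2q^2(p^2-q^2)} .
\end{equation}
Here $a_u=h_a(\sigma_a/u)/u$ if $a\in J$ and $a_u=1$ otherwise, and likewise for $b_u$. In
each piece all variables are positive, and the weight is $e^{-Ns}$ with $s$ their sum.

Define $\bar a_u$ and $\bar b_u$ by replacing $h_a(x)$ with $(1+x)^{-7/6}$ and $h_b(x)$
with $(1+x)^{-5/6}$. Then
\begin{equation}\label{kbar}
|k|\le C\bar k,\qquad
\bar k=\frac{|q|\,\bar a_u\bar b_v+|p|\,\bar a_v\bar b_u}{|pq|^2(|p|^2+|q|^2)} .
\end{equation}
Indeed $|p^2-q^2|\ge c(|p|^2+|q|^2)$ unless $p,q$ lie on one ray and $|v/u-1|\le\frac14$.
In that case the numerator of \eqref{k} is holomorphic in $v$ for $|v/u-1|<\frac12$ and
vanishes at $v=u$, so the Schwarz lemma applies.

We have $\int e^{-\sigma}\bar a_u\,d\sigma\le6$ and
$\int e^{-\sigma}\bar b_u\,d\sigma\le C|p|^{-1/2}$ when these variables are present.
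Since $(|p|+|q|)^{-3/2}$ is locally integrable in $(|p|,|q|)$, the function $e^{-s}\bar k$
is integrable. Finally, each piece is a measure homogeneous of degree $\frac13$ in its
variables. With $s=u(\rho)$ it therefore factors into $d\rho$ times a finite measure.
Scaling by $\rho$ turns $u+v\le s$ into $|p|^3+|q|^3\le1$.
\end{proof}

\section{Resummation in the genus}\label{sec:resum}

\subsection{The Borel transform}

Let $\mu_r$ be the measure $dx_1\cdots dx_{r-1}\prod_{i=1}^rx_i^{-2/3}d\mu(p_i,q_i)$, where
$x$ runs over the simplex $x_i\ge0$, $\sum x_i=1$. By Dirichlet's integral its total
variation is at most $C^r/\Gamma(r/3)$. For $s=u(\rho)$ put
$G_{il}=G(\rho x_i^{1/3}p_i,\rho x_l^{1/3}q_l)$.

\begin{proposition}\label{transform}
The series
\begin{equation}\label{borel}
\begin{aligned}
\hat F(s)&=\frac1s\sum_{r\ge1}\frac{(-1)^{r-1}}r\Big(\frac\rho3\Big)^r
\int G_{12}G_{23}\cdots G_{r1}\,d\mu_r,\\
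\hat Z(s)&=\frac1s\sum_{r\ge1}\frac1{r!}\Big(\frac\rho3\Big)^r\int\det(G_{il})\,d\mu_r
\end{aligned}
\end{equation}
converge locally uniformly on $\Omega$ and represent the Borel transforms. For sources
$\xi_i$, the function $\hat W_n$ is the coefficient of $\epsilon_1\cdots\epsilon_n$ in the
first series, formed with $G_{f,\sum\epsilon_i\xi_i}$.
\end{proposition}

\begin{proof}
All points $(x_i^{1/3}p_i,x_l^{1/3}q_l)$ lie in the compact set
\[
\Lambda=\{(p,q)\in Y^2:\ p=q\ \text{ or }\ |p|^3+|q|^3\le1\}.
\]
Let $s\in\Omega$. Then $f$ is holomorphic near $\rho Y$ and maps it onto the three prongs.
From $f\,y(f)f'=\zeta^2$ we see that $f$ and $f'$ do not vanish for $\zeta\ne0$.

We claim that $f(\rho p)+f(\rho q)\neq0$ on $\Lambda\setminus\{0\}$. This is clear if $p=q$
or $pq=0$. Otherwise a zero means $z_j(s_1)=-z_l(s_2)$ with $s_1,s_2,s_1+s_2$ on the segment
$(0,s]$. Both $z_j(s_1+\sigma)$ and $-z_l(s_2-\sigma)$ solve $2z\,y(z)\,dz=d\sigma$, so they
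coincide. Letting $\sigma\to s_2$ gives $z_j(s_1+s_2)=0$, a contradiction.

As $G$ is holomorphic at $(0,0)$, the function $G(\rho p,\rho q)$ is holomorphic in $\rho$
and locally bounded, uniformly on $\Lambda$. The factor $1/\Gamma(r/3)$ now gives
convergence.

To identify the Taylor coefficients in $\rho$, apply Proposition~\ref{measure} to a monomial
in \eqref{det} and substitute $\rho_i=\rho x_i^{1/3}$. Then $\sum u(\rho_i)=s$ and
$\prod d\rho_i=s^{-1}(\rho/3)^r\prod x_i^{-2/3}\,dx\,ds$. So the Laplace transform of each
Taylor term of \eqref{borel} is the corresponding term of the formal series. In particular
only powers of $\rho^3$ occur, and the sums are functions of $s$. For sources, use the same
argument with values in the Banach algebra $\C[\epsilon]/(\epsilon_1^2,\dots,\epsilon_n^2)$.
\end{proof}

This proves Theorem~\ref{main}(b).

\subsection{Summability}\label{sec:sum}

Let $D_\epsilon=\{\zeta:|\Im u(\zeta)|<\epsilon\}$. This is a neighbourhood of six rays.

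\begin{lemma}\label{koebe}
If $\Omega$ contains the strip $|\Im s|<4\epsilon$, then $f$ is injective on
$D_{2\epsilon}$. For $|\Im u(\rho)|<\epsilon$ and $\zeta,\eta\in\rho Y$ one has, uniformly in
$\rho$,
\[
|G(\zeta,\eta)|\le C(1+|\zeta|)(1+|\eta|).
\]
\end{lemma}

\begin{proof}
Let $f(\zeta_1)=f(\zeta_2)$ with $\zeta_i\in D_{2\epsilon}$. We may assume
$0<|s_1|\le|s_2|$, where $s_i=u(\zeta_i)$. For $\sigma\in[0,s_1)$ continue $\zeta_i(\sigma)$
by $u(\zeta_i(\sigma))=s_i-\sigma$. These points are non-zero and lie in $D_{4\epsilon}$.
Their images under $f$ solve the same equation $2z\,y(z)\,dz=-d\sigma$, so they coincide.
As $\sigma\to s_1$ the first image tends to $0$, hence so does $\zeta_2(\sigma)$. Since $f$
is injective near $0$, the two paths end alike, and therefore $\zeta_1=\zeta_2$.

For $\zeta,\eta\in\rho Y$ we have $|\zeta+\eta|\ge\frac12(|\zeta|+|\eta|)$. Near $(0,0)$ the
function $G$ is bounded. Elsewhere, for small $c$, the disc of radius $c(1+|\zeta|)^{-2}$
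about $\zeta$ lies in $D_{2\epsilon}$ and does not contain $-\eta$. Koebe's quarter theorem
gives
\[
|f(\zeta)-f(-\eta)|\ge\tfrac c4(1+|\zeta|)^{-2}|f'(\zeta)| .
\]
The same holds with $\zeta$ and $\eta$ exchanged. Take the geometric mean.
\end{proof}

\begin{theorem}\label{summable}
If $\Omega$ contains a strip around $\R$, then $Z$ and all $W_n$, $n\geq0$, with arbitrary
sources are Borel summable along $\R_+$. On a narrower strip
$\hat Z(s)=O(e^{\kappa|s|})$ for every $\kappa>0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{koebe}, $|G_{il}|\le C_\kappa e^{\kappa|s|(x_i+x_l)}$ for every $\kappa>0$.
Since $\sum x_i=1$, Hadamard's inequality gives
\[
|s\hat F(s)|\le e^{2\kappa|s|}\sum_{r\ge1}\frac{(C'_\kappa|s|)^{r/3}}{\Gamma(r/3)},\qquad
|s\hat Z(s)|\le e^{2\kappa|s|}\sum_{r\ge1}\frac{r^{r/2}}{r!}\,
\frac{(C'_\kappa|s|)^{r/3}}{\Gamma(r/3)} .
\]
The first sum grows at most exponentially. The second is $e^{o(|s|)}$, because
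$(r^{r/2}/r!)^{1/r}\to0$.

A source composed with $f$ is a polynomial in $f$ and in functions $1/(f-z_*)$ with
$z_*\notin U$. These are holomorphic and injective on $D_{2\epsilon}$. By Koebe's distortion
theorem in the coordinate $u$, they are $O(e^{C|u|})$ on $D_\epsilon$. So the bound on
$G_{il}$ holds with sources for some $\kappa$, which suffices for $\hat W_n$.
\end{proof}

Multiplication by $N$ differentiates the Borel transform, so Theorem~\ref{main}(c) follows.
The same estimate justifies Fubini's theorem. Hence for $N>0$ the Borel sum of $Z$ is the
convergent Fredholm series \eqref{det}, with $A$ acting by the integral \eqref{Aint}.

\subsection{Singularities}

\begin{proposition}\label{sing}
Let $[0,s_*)\subset\Omega$, and let each $z_j(s)$ tend to a point
$z_j^*\in U\setminus\{0\}$ as $s\to s_*$. Let $m\ge1$ be the highest order of vanishing of
$y$ at these points, and $\gamma=m/(m+1)$. Then $\Omega$ contains a disc about $s_*$ slit
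along $[1,\infty)s_*$. As $s\to s_*$ with $|\arg(1-s/s_*)|\le\pi-\epsilon$,
\[
\hat F=\frac1{4\pi}\sum_j\frac{z_j'}{z_j}+o(|s-s_*|^{-\gamma}),\qquad
\hat W_1(\xi)=\frac1{2\pi}\sum_j\xi(z_j)\frac{z_j'}{z_j}+o(|s-s_*|^{-\gamma}).
\]
\end{proposition}

\begin{proof}
If $y$ vanishes to order $m_j$ at $z_j^*$, then $z_j$ is a convergent series in
$(s_*-s)^{1/(m_j+1)}$ with non-zero linear term. This gives the slit disc and
$z_j'=O(|s-s_*|^{-\gamma})$. Put $\delta=|1-s/s_*|$. In the stated region
$|1-xs/s_*|\ge c(\delta+1-x)$ for $0\le x\le1$.

Since $z_j^*\ne0$, the claim in the proof of Proposition~\ref{transform} also holds at
$s=s_*$. So the denominators of $G$ stay away from zero outside a neighbourhood of $(0,0)$,
and on $\Lambda$
\[
|G(\rho p,\rho q)|\le C(\delta+1-|p|^3)^{-\gamma/2}(\delta+1-|q|^3)^{-\gamma/2}.
\]
In \eqref{borel}, the three atoms of the term $r=1$ contribute
$\frac1{4\pi}\sum_jz_j'/z_j-\frac1{4\pi s}$. On the support of $\mu'$ at most one of the two
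factors above is large, so $\mu'$ contributes $O(\delta^{-\gamma/2})$. For $r\ge2$ the
integrand is at most $C^r(\delta+1-\max x_i)^{-\gamma}$. After multiplication by
$\delta^\gamma$ it is bounded by $C^r$ and tends to $0$ almost everywhere. By dominated
convergence the sum over $r\ge2$ is $o(\delta^{-\gamma})$.

A source multiplies the contribution of the $j$-th atom by $1+2\epsilon_1\xi(z_j)$ and does
not affect the estimates.
\end{proof}

If $m=1$, then $\hat F=(\kappa_*+o(1))(1-s/s_*)^{-1/2}$ with
\begin{equation}\label{kappa}
\kappa_*=\frac1{4\pi}\lim_{s\to s_*}(1-s/s_*)^{1/2}\sum_j\frac{z_j'}{z_j}
=\frac1{8\pi}\sum_{j:\,y(z_j^*)=0}\big(-s_*(z_j^*)^3y'(z_j^*)\big)^{-1/2}.
\end{equation}
The limit fixes the square roots. The transfer theorem \cite[Theorems VI.3 and VI.5]{FS}
gives the following.

\begin{corollary}\label{largeg}
Let $\Omega$ contain the disc $|s|\le R$ except for finitely many points $s_*$ of modulus
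$R$, at each of which Proposition~\ref{sing} applies with $m=1$. Then
\[
F_g=\frac{(2g-3)!}{\sqrt{2\pi g}}\Big(\sum_{s_*}\kappa_*s_*^{3-2g}+o(R^{-2g})\Big).
\]
\end{corollary}

For continuation beyond $\Omega$ we have the following result, proved in
Appendix~\ref{app}.

\begin{theorem}\label{endless}
Let $y$ be entire and let the metric $|z\,y(z)\,dz|$ on $\C$ be complete. Suppose that the
set of critical values of $2\theta$ is (i) finite or (ii) contained in $\Z v_1$. Fix a small
$s_0>0$. For every $L$ there is a set $\V_L$ such that $\hat F$ and $\hat Z$ continue
analytically along every path from $s_0$ of length less than $L$ that avoids $\V_L$. In case
(i), $\V_L$ is a finite set of integer combinations of critical values. In case (ii),
$\V_L=\Z v_1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}(d)]
Here $\theta$ is a polynomial and $U=\C$. The complement of $\Omega$ lies in the finitely many
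half-lines $[1,\infty)v$, where $v\neq0$ is a critical value of $2\theta$. If no prong in
direction $0$ meets a zero of $y$, then $\Omega$ contains $\R$ and hence a strip around it.
Part (c) applies.

Otherwise Proposition~\ref{sing} applies at some $s_*>0$. The points $z_j^*$ are distinct,
since two prongs with a common end would enclose a region on whose boundary $\Im\theta=0$.
Also $z_j^*\ne-z_l^*$, since $\theta$ is odd and $2\theta(z_j^*)=s_*$. So the squares
$(z_j^*)^2$ are distinct and non-zero. By Vandermonde's determinant, the leading
singularities of $\hat W_1(\xi)$ cannot cancel for all of $\xi=z^5,z^7,z^9$. Hence one of
$\partial_{t_2}F$, $\partial_{t_3}F$, $\partial_{t_4}F$ is not summable. The last assertion of
(d) is Theorem~\ref{endless}(i).
\end{proof}

\subsection{Negative parameters and Weil--Petersson volumes}

\begin{proof}[Proof of Corollary~\ref{cor}(a)]
Take $y=z(1-2z^2\cos\alpha+z^4)$ with $\frac{3\pi}5<\alpha<\frac{2\pi}3$. Then
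$t_2=6\cos\alpha<0$ and $t_3=-15$. The non-zero roots are $\pm e^{\pm i\alpha/2}$, and
\[
\theta(e^{i\alpha/2})=\tfrac2{105}\big(7e^{3i\alpha/2}-3e^{7i\alpha/2}\big)\neq0 .
\]
The imaginary part is positive at $\alpha=\frac{3\pi}5$ and negative at
$\alpha=\frac{2\pi}3$. Choose $\alpha$ where it changes sign ($t_2\approx-2.21$). The
non-zero critical values of $2\theta$ are then $\pm R$ for some $R>0$.

If $R\in\Omega$, then $\Omega=\C$. In that case $f$ is entire with $\theta\circ f=\zeta^3/3$,
which is impossible because $\theta$ has degree $7$. So a prong meets a zero at $s=R$. The real
prong does not. Hence the two complex conjugate prongs meet conjugate simple zeros. For
$z_*^2=e^{i\alpha}$ we have $z_*^3y'(z_*)=4iz_*^5\sin\alpha$, which is not real because
$\cos\frac{5\alpha}2\ne0$. Thus \eqref{kappa} gives $\kappa_*\ne0$, and $\hat F$ is singular at
$R$.

To make all $t_l$ negative, add $\epsilon\sum_{l\ge3}z^{2l+1}/l!$ to $y$, with $\epsilon>0$
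small. By the change of sign, we can adjust $\alpha$ slightly so that the critical value stays
real. The two prongs still end at the perturbed zeros. Away from the zeros this is continuous
dependence for an ordinary differential equation. Near them, $s_*-2\theta$ is the square of a
local coordinate that depends continuously on the parameters. By continuity $\kappa_*$ stays
non-zero.
\end{proof}

In the $\Phi^3_D$-model the moments are given in \cite[Section 3.4]{GHW}. Suppose that the
coupling $\lambda$ is imaginary, that the constant $c$ defined there is real with $c>-1$, and
that $\varrho_0>0$. This holds for small $|\lambda|$. Then $\mathsf m$ has an atom of mass
$4|\lambda|^2/V$ at $(4F_{\underline n}^2+c)^{1/2}$ for each multi-index $\underline n$, where
$F_{\underline n}$ are the renormalised eigenvalues. As in \cite{GHW}, we keep the moments fixed
and expand in $N=V/(2\lambda)^2$. By Theorem~\ref{summable} and the next proof, the Laplace
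integral for $Z$ converges for every real $N\neq0$, including the physical value.

\begin{proof}[Proof of Corollary~\ref{cor}(b)]
On $U=\C\setminus\pm\operatorname{supp}\mathsf m$ we have
\[
y(z)=\varrho_0z+\int\frac{z^3\,d\mathsf m(e)}{e^3(e^2-z^2)} .
\]
The sources $z/(e^2-z^2)$ with $e\in\operatorname{supp}\mathsf m$, and their derivatives in $e$,
have no poles in $U$. By Theorem~\ref{summable} it suffices to continue the $z_j$ to a
half-strip around $\R_+$. Let $m_1=\mathsf m(\{e_1\})$.

On $[0,e_1)$ the function $\theta$ increases from $0$ to $\infty$, and $e^{-2\theta/m_1}$ is a
local coordinate at $e_1$. So the real prong continues to a neighbourhood of $\R_+$ and to a
right half-plane.

Let $z=re^{i\beta}$ lie in the open first quadrant $Q$. There $\Im(y/z)>0$, so $\theta'\neq0$.
Moreover
\[
\theta(z)=\frac{\varrho_0z^3}3+\int\Big(\artanh\frac ze-\frac ze-\frac{z^3}{3e^3}\Big)d\mathsf m(e).
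\]
The integrand divided by $z^3$ is $\int_0^1v^4z^2e^{-3}(e^2-v^2z^2)^{-1}dv$, which has positive
imaginary part. Keeping only the atom at $e_1$ gives
\begin{equation}\label{herglotz}
\Im\big(e^{-3i\beta}\theta(z)\big)\ge m_1\Im\Big(e^{-3i\beta}\artanh\frac z{e_1}\Big)
+\frac{m_1r}{e_1}\sin2\beta .
\end{equation}
Let a sequence $z$ tend to the boundary of $Q$ in the sphere, with $\theta(z)\to\vartheta\in\C$
and $\Re\vartheta<0$. We claim $\Im\vartheta\ge\pi m_1/2$.

The limit is not on the imaginary axis, where $\Re\theta=0$. Nor is it in $[0,e_1]$, where
$\theta$ is non-negative or infinite. If it lies in $(e_1,\infty)$, the claim follows from
\eqref{herglotz}. If it is $\infty$, then $\artanh(z/e_1)\to i\pi/2$, and \eqref{herglotz}
forces $\sin2\beta\to0$. For $\beta\to0$ it gives the claim. For $\beta\to\pi/2$ it gives
$\Re\vartheta\ge0$, which is excluded.

Hence $\theta|_Q$ is a proper local homeomorphism, and so a covering, over the half-strip
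$\Re\vartheta<0$, $|\Im\vartheta|<\pi m_1/2$. Let $w(\vartheta)$ be the inverse branch that
leaves $0$ at the angle $\pi/3$. The other two prongs are $-w(-s/2)$ and its mirror image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}(c)]
The volumes correspond to $T_0=1$ and $t_{l+1}=-(-2\pi^2)^l/l!$ \cite{MZ}, that is, to
$y=\sin(2\pi z)/(2\pi)$. The metric $|zy\,dz|$ is complete, since $|zy|$ is bounded below outside
small disjoint discs about $\frac12\Z$. The critical values are
$2\theta(k/2)=(-1)^{k+1}k/(4\pi^2)$. So $\Omega$ is the plane slit along the real half-lines
$|s|\ge1/(4\pi^2)$. Apply Theorems~\ref{summable} and~\ref{endless}(ii).
\end{proof}

As a check, \eqref{kappa} gives $\kappa_*=1/\sqrt2$ at $s_*=1/(4\pi^2)$. Corollary~\ref{largeg}
then yields $V_{g,0}\sim(2g-3)!\,(4\pi^2)^{2g-3}/\sqrt{\pi g}$, in agreement with \cite{W}.

\subsection{Remarks on topological recursion}\label{sec:TR}

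Let $q$ be a meromorphic quadratic differential on a compact Riemann surface. Assume that it has
zeros and poles, that all zeros are simple and that no pole is simple. Let $\Sigma$, of genus $h$,
be the double cover on which $\omega_{0,1}=\sqrt q$ is defined. Let $B$ be the Bergman kernel
normalised on a choice of $\mathcal A$-cycles. Near each point $o\in\Sigma$ above a zero, choose
$\zeta$ with $\omega_{0,1}=\zeta^2d\zeta$. Let $\omega_{g,n}$ be given by topological recursion with
residues at these points, with the sign $\omega_{1,1}=d\zeta/(8\zeta^4)+\dots$ Put
$F_g=\frac1{2g-2}\sum_o\operatorname{Res}_o\frac{\zeta^3}3\omega_{g,1}$.

\begin{theorem}\label{quad}
Suppose that no trajectory $\Im(e^{-i\varphi}\sqrt q)=0$ has both ends at zeros of $q$. Then
$F=\sum_{g\ge2}N^{2-2g}F_g$ and $Z=e^F$ are Borel summable in direction $\varphi$. The Laplace
integral for $Z$ converges for $\Re(e^{i\varphi}N)>0$.
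\end{theorem}

\begin{proof}
Let $\varphi=0$, and let $f_o$ be the inverse of the coordinate at $o$. Expand
\[
B(f_o(\zeta),f_{o'}(\eta))-\delta_{oo'}\frac{d\zeta\,d\eta}{(\zeta-\eta)^2}
=d_\zeta d_\eta\sum_{k,l\ge1}c^{oo'}_{kl}\zeta^k\eta^l,\qquad
\ell(P)=e^{\frac12\sum c^{oo'}_{kl}\partial^o_k\partial^{o'}_l}P\Big|_{x=0},
\]
with one set of variables $x^o$ for each $o$. By \cite{Eyn14,DOSS}, $\omega_{g,n}$ is a sum over
stable graphs with $\psi$-class integrals at the vertices and the $c^{oo'}_{kl}$ on the edges. The
residue defining $F_g$ inserts $\tau_1$ at a vertex. By the dilaton equation, the sum over the
vertices gives the factor $2g-2$. So the graph sum says $Z=\ell(\prod_o\tau(\xi^o))$.

By \eqref{tau}, the product is a series \eqref{det} with an additional sum over labels
$o_1,\dots,o_r$ and the block diagonal kernel $\delta_{oo'}G_{\mathrm{id},\xi^o}$. Expand it in
minors of $\delta_{oo'}E_{\mathrm{id},\xi^o}$. In a non-zero minor the rows and columns can be paired
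with equal labels. Put $P_i=f_{o_i}(\zeta_i)$ and $Q_i=f_{o_i}(-\eta_i)$. The minor is a product of
Cauchy determinants times the exponential of a linear form in $x$. Since $B=d\,d\log\mathsf E$ for
the prime form $\mathsf E$, the functional $\ell$ maps it to
\[
\Pi=\frac{\prod_{i<l}\mathsf E(P_i,P_l)\mathsf E(Q_l,Q_i)}{\prod_{i,l}\mathsf E(P_i,Q_l)} .
\]
Let $\Theta$ be the Riemann theta function, $\mathfrak a$ the Abel map, and
\[
S_\nu(P,Q)=\frac{\Theta(\nu+\mathfrak a(P-Q))}{\Theta(\nu)\mathsf E(P,Q)} .
\]
Fay's identity \cite[Corollary 2.19]{Fay} states
$\Theta(\nu)\det S_\nu(P_i,Q_l)=\Theta(\nu+\sum_i\mathfrak a(P_i-Q_i))\,\Pi$. The integral of the
right side over $\nu\in[0,1]^h$ is $\Pi$. Resumming the minors, we obtain
\begin{equation}\label{genus}
Z=\int_{[0,1]^h}\Theta(\nu)\det(1+AG^\nu)\,d\nu,\qquad
G^\nu_{oo'}(\zeta,\eta)=S_\nu(f_o(\zeta),f_{o'}(-\eta))-\frac{\delta_{oo'}}{\zeta+\eta}.
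\end{equation}
Half-differentials are trivialised by $\sqrt{d\zeta}$. For $h=0$ there is no integral and
$\Theta=1$.

By \cite[Lemma 3.1 and Sections 3.4--3.5]{BS}, the trajectories from the zeros cut the base into
finitely many horizontal strips and half-planes. Each boundary line contains one zero, and its ends
tend to poles. Hence for small $\epsilon$ the $f_o$ extend to embeddings of $D_{2\epsilon}$ with
disjoint images, and each of the six arms converges to a pole. Their lifts to the universal cover of
$\Sigma$ are therefore relatively compact. In a smooth metric on $\Sigma$ this gives
$|S_\nu(P,Q)|\le C/\operatorname{dist}(P,Q)$ on these lifts, for $\nu$ in a compact set on which
$\Theta\ne0$. For small $c$, the discs of radius $c(1+|\zeta|)^{-2}$ about points of $D_\epsilon$
are each mapped into one of finitely many charts. Koebe's theorem in these charts gives the bound of
Lemma~\ref{koebe} for $G^\nu$.

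By Fay's identity, $\Theta(\nu)\det(G^\nu_{il})$ is entire in $\nu$. Each point of $[0,1]^h$ is the
centre of a small complex disc on whose boundary $\Theta\neq0$. By the maximum principle and
compactness, the Hadamard bound for $\Theta(\nu)\det(G^\nu_{il})$ therefore holds uniformly on
$[0,1]^h$. The sum over labels costs a factor $C^r$. The proofs of Proposition~\ref{transform} and
Theorem~\ref{summable} now apply to \eqref{genus}.

Finally $\hat F=\sum_{n\ge1}(-1)^{n-1}\hat Z^{*n}/n$. The $n$-fold convolution is bounded by
$C^ne^{|s|}|s|^{n-1}/(n-1)!$ on the strip, so $F$ is summable too.
\end{proof}

\section{Summary}

The sum over the genus is computed in three steps:
\begin{enumerate}
\item Form $\theta$ from the parameters $t$ and follow its three prongs.
\item If they continue along a strip, form $G$ as in \eqref{boxed}.
\item Evaluate the Fredholm series \eqref{det} with the integral \eqref{Aint}. The result is the
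Borel sum of $\exp((-\Delta_t+F_2)/N^2)1$.
\end{enumerate}
If a prong ends at a zero of $y$ instead, Proposition~\ref{sing} describes the obstruction.

Some questions remain. The converse in Theorem~\ref{main}(d) concerns $F$ together with its
derivatives. For $F$ alone we prove it only when the leading terms in Proposition~\ref{sing} do not
cancel, for instance when a single prong is stopped first. We have not determined the singularities
of $\hat F$ on the other sheets, nor proved endless continuability in Theorem~\ref{quad}. In the
$\Phi^3_D$-model we have not treated continuous spectra, nor identified the Borel sum with a matrix
integral.

\appendix
\section{Lemmas relevant for Theorem \ref{endless}}\label{app}

Each term of \eqref{borel} is an integral over a simplex. We move the simplex as $s$ moves. Unlike
the convolution products in \cite{Sau,KaS}, our integrands are also singular on hyperplanes
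$s_i\pm s_l=0$. We therefore move all coordinates by one odd vector field on $\C$.

Let $\V$ be the set of critical values $\{0,\pm v_1,\dots,\pm v_K\}$ in case (i), and $\V=\Z v_1$,
$K=1$, in case (ii). Choose $r_0>s_0$ such that the discs of radius $2r_0$ about the points of $\V$
are disjoint. Let $\mathcal X$ be the space of smooth odd Lipschitz maps $\chi:\C\to\C$ that vanish
on $\V$ and are complex linear on $|s|\le r_0$. For $\bs\in\C^n$ put
\[
\chi[\bs]=\sum_i\chi(s_i),\qquad \dd(\bs)=\sup\{|\chi[\bs]|:\chi\in\mathcal X,\ \Lip\chi\le1\}.
\]
In case (i), choose smooth odd real functions $\psi_k$ with $\psi_k(v_k)=1$, supported within $r_0$
of $\pm v_k$. In case (ii), choose a smooth odd real Lipschitz function $\psi_1$ that vanishes on
$|s|\le r_0$ and has $\psi_1(lv_1)=l$ for $l\in\Z$. Constants never depend on $n$ or $r$ unless we
say so.

\begin{lemma}\label{integer}
There is $C_0$ such that for every $\bs$ there are integers $n_k$ with
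\[
|\psi_k[\bs]-n_k|\le C_0\dd(\bs),\qquad \Big|\sum_is_i-\sum_kn_kv_k\Big|\le C_0\dd(\bs).
\]
\end{lemma}

\begin{proof}
Put $x_i=\psi_k(s_i)$ and $\mathsf n(x)=\#\{i:x_i>x\}-\#\{i:x_i<-x\}$. Let $g:\R\to\R$ be smooth, odd
and zero on $\Z$, with $|g'|\le1$. Then $g\circ\psi_k\in\mathcal X$, so
$\sum_ig(x_i)=\int_0^\infty g'\mathsf n$ is at most $\Lip(\psi_k)\dd(\bs)$. By duality the supremum over
$g$ is $\sum_{l\ge0}\min_c\int_l^{l+1}|\mathsf n-c|$. Each minimum is attained at a median $c_l$, which
can be taken in $\Z$. Since $\psi_k[\bs]=\int_0^\infty\mathsf n$, the first inequality holds with
$n_k=\sum_lc_l$. The second follows because $s-\sum_kv_k\psi_k(s)$ belongs to $\mathcal X$.
\end{proof}

Let $\Delta=\{\bs\in\R_+^n:\sum s_i=s_0\}$. Call a polygonal path $\gamma$ from $s_0$
\emph{admissible} if it has length at most $L$ and distance at least $\delta\in(0,1]$ from $\V_L$. We
parametrise it by arc length.

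\begin{lemma}\label{flow}
For every $L$ there is a set $\V_L$ as in Theorem~\ref{endless} with the following property. For every
$\delta$ there is $M$, and for every $n$ a smooth vector field $X$ on an open subset of $\C^n$ with
$\sum X_i=1$, such that $\dot\bs=\dot\gamma X(\bs)$ is solvable along every admissible path for all
initial points in $\overline\Delta$. Moreover:
\begin{enumerate}
\item[(a)] each of the functions $\lambda=s_i-v$ ($v\in\V$) and $\lambda=s_i\pm s_l$ satisfies
$|\dot\lambda|\le M|\lambda|$;
\item[(b)] the derivative of the flow has $\ell^1$ operator norm at most $M$;
\item[(c)] $X_i/s_i$ is smooth, and it equals $1/\sum_ls_l$ if all $|s_l|\le r_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i) there is $C_1$ such that, for $\chi\in\mathcal X$, the function
$s\mapsto d\psi_k(s)\,\chi(s)$ lies in $\mathcal X$ and has Lipschitz constant at most $C_1\Lip\chi$.
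Put $\V_L=\{\sum n_kv_k:|n_k|\le2C_1L+1\}$. In case (ii) put $\V_L=\V$. Let $\dd_0=\delta/C_0$ and
$M_0=e^{2L/\dd_0}$, and let $\mathcal R$ be the region $\|\bs\|_1<2M_0s_0$, $\dd(\bs)>\dd_0/2$.

The functions $\chi(s)/s$ with $\chi\in\mathcal X$, $\Lip\chi\le1$ are bounded and equicontinuous on
$|s|\le2M_0s_0$. By the Arzel\`a--Ascoli theorem there are finitely many of them,
$\chi_1,\dots,\chi_I$, independent of $n$, such that the numbers $a_\alpha=\chi_\alpha[\bs]$ satisfy
$\max|a_\alpha|\ge\frac34\dd(\bs)$ on $\mathcal R$. Choose an integer $m$ with $I^{1/2m}\le\frac32$ and
put
\[
\chi_\bs=\frac{\sum_\alpha|a_\alpha|^{2m-2}\,\overline{a_\alpha}\,\chi_\alpha}
{\sum_\alpha|a_\alpha|^{2m}}\in\mathcal X,\qquad X_i(\bs)=\chi_\bs(s_i).
\]
Then $\sum X_i=1$ and (c) holds. By H\"older's inequality $\Lip\chi_\bs\le2/\dd(\bs)$.

Consider a solution as long as it stays in $\mathcal R$. It has $\sum s_i=\gamma$. In case (i),
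\[
\Big|\frac d{dt}\psi_k[\bs]\Big|\le C_1\Lip(\chi_\bs)\,\dd(\bs)\le2C_1 .
\]
Initially $\psi_k[\bs]=0$, so $|\psi_k[\bs]|\le2C_1L$. If $\dd(\bs)<\dd_0$, then Lemma~\ref{integer} puts
$\gamma$ at distance less than $\delta$ from $\V_L$, in either case. So $\dd(\bs)\ge\dd_0$, also at the
initial point, and $\Lip\chi_\bs\le2/\dd_0$. As $\chi_\bs$ is odd and vanishes on $\V$, this gives (a)
and $\|\bs\|_1\le M_0s_0$. Hence the solution never leaves $\mathcal R$.

Each $a_\alpha$ is $1$-Lipschitz for the $\ell^1$ norm. The coefficients of $\chi_\bs$ are smooth functions
of the $a_\alpha$ on a fixed compact set. Also $\sum_i|\chi_\alpha(s_i)|\le\|\bs\|_1$. So $DX$ has bounded
$\ell^1$ operator norm, and Gronwall's inequality gives (b).
\end{proof}

Now split each factor $A$ into the $39$ pieces of Proposition~\ref{measure}. The $r$-th term of
$\hat F(s_0)$ or $\hat Z(s_0)$ becomes a sum of $39^r$ integrals $\int_\Delta\Phi\,ds_1\cdots ds_{n-1}$
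with $n\le4r$. The $s_i$ are the variables $u,v,\sigma_a,\sigma_b$ of the pieces. The integrand $\Phi$ is
the product of $r$ densities and of $\pm\frac1r\prod G$ or $\frac1{r!}\det G$. Let $\bar\Phi$ be the
product of the corresponding majorants $|p|^{-2}$ or $\bar k$. By homogeneity and Dirichlet's integral,
$\int_\Delta\bar\Phi\le C^r/\Gamma(r/3)$.

\begin{lemma}\label{integrand}
The function $\Phi$ continues analytically along every trajectory of Lemma~\ref{flow} that starts at
$\bs^0\in\Delta$, and $|\Phi(\bs)|\le C^r\bar\Phi(\bs^0)$ along it.
\end{lemma}

\begin{proof}
By Lemma~\ref{flow}(a), each listed function $\lambda$ either vanishes identically or has a logarithm that
moves along a path of length at most $ML$. The first case occurs only for $s_i-s_l$.

Consider a factor $G(p,q)$, where $u=u(p)$ and $v=u(q)$ are among the $s_i$, possibly the same one. The
path of $u$ has bounded length and avoids $\V$. By completeness, $f$ continues along it and stays in a fixed
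compact set. If $u$ is initially very small, $p$ stays in a small disc on which $f$ is the original germ.
Otherwise $u$ stays at a fixed distance from $\V$. In both cases $f'(p)=p^2/\theta'(f(p))$ is bounded. If $u$
and $v$ are both very small initially, $(p,q)$ stays in a bidisc on which $G$ is holomorphic and bounded.
Otherwise $|u+v|$ is bounded below. Since
\[
u+v=u(p)-u(-q)=2\theta(f(p))-2\theta(-f(q)),
\]
so are $|p+q|$ and $|f(p)+f(q)|$. Thus $G$ is bounded.

The functions $h_a,h_b$ continue along all paths that avoid $0$ and $-1$. For a ratio $x=\sigma/u$, the
logarithms of $x$ and $1+x$ move along paths of bounded length. If $x$ starts near $0$, it stays in the disc
of convergence. If it starts near $\infty$, it stays there and winds a bounded number of times, so the bounds
$|x|^{-7/6}$ and $|x|^{-5/6}$ persist. Otherwise it stays in a compact part of the universal cover. Hence
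$|a_u|$ and $|b_u|$ are bounded by a constant times the initial values of $\bar a_u$ and $\bar b_u$. This
remains true if $u$ is multiplied by a factor close enough to $1$.

It remains to treat the denominator $p^2-q^2$ in \eqref{k}. Fix a small $c>0$. If initially
$|u-v|\ge c(u+v)$, then $|u^2-v^2|\ge c'(|u|+|v|)^2$ throughout. This gives
$|p^2-q^2|\ge c''(|p|^2+|q|^2)$. Otherwise $v/u$ stays close to $1$, and $q/p$ stays close to a fixed cube
root of unity. If that root is not $1$, the same lower bound holds. If it is $1$, the numerator vanishes at
$v=u$ and the Schwarz lemma applies as in \eqref{kbar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{endless}]
By approximation it suffices to treat polygonal paths $\gamma$ of length less than $L$ that avoid $\V_L$.
Choose $\delta$ so that all initial parts of $\gamma$, prolonged by any short segment, are admissible. For $s$
in a disc of fixed small radius about $\gamma(t)$, let $\Psi_s$ be the flow along $\gamma|_{[0,t]}$ followed by
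the segment to $s$. Put
\[
I_t(s)=\int_\Delta\Psi_s^*(\Phi\,ds_1\wedge\dots\wedge ds_{n-1}).
\]
A determinant is at most the product of the $\ell^1$ norms of its columns. So the Jacobian is at most $(2M)^n$
by Lemma~\ref{flow}(b). By Lemma~\ref{integrand}, $I_t$ is continuous and $|I_t|\le C^r/\Gamma(r/3)$.

We show that $I_t$ is holomorphic. Let $T$ be a triangle in the disc. The pull-back of
$\Phi\,ds_1\wedge\dots\wedge ds_n$ to $T\times\Delta$ is closed, and its integral over $\partial T\times\Delta$
is $\pm\oint_{\partial T}I_t\,ds$. Apply Stokes' theorem with the cut-off
$\prod_i\kappa(\epsilon\log(s_i^0/s_0))$, where $\kappa$ is smooth, compactly supported and equal to $1$ near
$0$. The differential of the cut-off is a combination of the forms $ds_i^0/s_i^0$ with coefficients
$O(\epsilon)$. By Lemma~\ref{flow}(c), $s_i=s_i^0e^{\lambda_i}$ with $\lambda_i$ smooth on
$T\times\overline\Delta$. Hence $ds_i^0\wedge ds_i=O(s_i^0)$. For fixed $n$ the error term is therefore
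$O(\epsilon)\int_\Delta\bar\Phi$. Letting $\epsilon\to0$ gives $\oint I_t\,ds=0$, and Morera's theorem applies.

For nearby $t<t'$ on one edge of $\gamma$, the functions $I_t$ and $I_{t'}$ agree on the prolongation of that
edge beyond $\gamma(t')$. So they continue each other. By Lemma~\ref{flow}(c) the flow near $s_0$ is a dilation,
so $I_0$ is the original integral. Finally $\sum_r39^rC^r/\Gamma(r/3)<\infty$. The sum over all pieces and all
$r$ thus converges uniformly and continues $\hat F$ and $\hat Z$ along $\gamma$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{GHW} H. Grosse, A. Hock, R. Wulkenhaar, A Laplacian to compute intersection numbers on
$\overline{\mathcal M}_{g,n}$ and correlation functions in NCQFT, arXiv:1903.12526.
\bibitem{Sok} A. Sokal, An improvement of Watson's theorem on Borel summability, J. Math. Phys. 21 (1980).
\bibitem{Wit} E. Witten, Two-dimensional gravity and intersection theory on moduli space, Surveys Diff. Geom. 1 (1991).
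\bibitem{Kon} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function,
Commun. Math. Phys. 147 (1992).
\bibitem{IZ} C. Itzykson, J.-B. Zuber, Combinatorics of the modular group II, Int. J. Mod. Phys. A7 (1992).
\bibitem{Eyn16} B. Eynard, Counting Surfaces, Birkh\"auser (2016).
\bibitem{Eyn19} B. Eynard, Large genus behavior of topological recursion, arXiv:1905.11270.
\bibitem{BEG} G. Borot, B. Eynard, A. Giacchetto, The factorial growth of topological recursion, arXiv:2409.17838.
\bibitem{Kap} A. Kapaev, Quasi-linear Stokes phenomenon for the Painlev\'e first equation, J. Phys. A 37 (2004).
\bibitem{AMNO} M. Alameddine, O. Marchal, N. Nikolaev, N. Orantin, Resurgence of tritronqu\'ees solutions of the
deformed Painlev\'e I equation, arXiv:2503.12290.
\bibitem{IK} K. Iwaki, O. Kidwai, Topological recursion and uncoupled BPS structures II, Commun. Math. Phys. 399 (2023).
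\bibitem{ALM} M. Alameddine, S. Laub, O. Marchal, Borel summation, exact WKB and the direct monodromy problem for
the six Painlev\'e equations, arXiv:2612.07304.
\bibitem{Nik} N. Nikolaev, Borel summability for nonlinear differential systems on characteristic domains,
arXiv:2201.04526.
\bibitem{W} Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen, R. Xia, Uniform large-genus asymptotics of
Weil--Petersson volumes, arXiv:2610.35492.
\bibitem{MSW} M. Mari\~no, R. Schiappa, M. Weiss, Nonperturbative effects and the large-order behavior of matrix
models and topological strings, Commun. Number Theory Phys. 2 (2008).
\bibitem{KRSST} J. Kager, J. Rodrigues, R. Schiappa, M. Schwick, N. Tamarin, Exact solutions to matrix models and
string theories: the local construction, arXiv:2602.15101.
\bibitem{EGGLS} B. Eynard, E. Garcia-Failde, P. Gregori, D. Lewa\'nski, R. Schiappa, Resurgent asymptotics of
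Jackiw--Teitelboim gravity and the nonperturbative topological recursion, arXiv:2305.16940.
\bibitem{KS} M. Kontsevich, Y. Soibelman, Analyticity and resurgence in wall-crossing formulas, arXiv:2005.10651.
\bibitem{IM} K. Iwaki, M. Mari\~no, Resurgent structure of the topological string and the first Painlev\'e
equation, SIGMA 20 (2024).
\bibitem{CW} M. Cafasso, C.-Z. Wu, Tau functions and the limit of block Toeplitz determinants, IMRN (2015).
\bibitem{ABDKS} A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, Blobbed topological
recursion and KP integrability, arXiv:2505.03545.
\bibitem{EGGGL} B. Eynard, E. Garcia-Failde, A. Giacchetto, P. Gregori, D. Lewa\'nski, Resurgent large genus
asymptotics of intersection numbers, arXiv:2309.03143.
\bibitem{EM} B. Eynard, M. Mari\~no, A holomorphic and background independent partition function for matrix models
and topological strings, J. Geom. Phys. 61 (2011).
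\bibitem{Sau} D. Sauzin, Nonlinear analysis with resurgent functions, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{KaS} S. Kamimoto, D. Sauzin, Iterated convolutions and endless Riemann surfaces, Ann. Sc. Norm. Super.
Pisa 20 (2020).
\bibitem{DVV} R. Dijkgraaf, H. Verlinde, E. Verlinde, Loop equations and Virasoro constraints in non-perturbative
two-dimensional quantum gravity, Nucl. Phys. B348 (1991).
\bibitem{Zhou} J. Zhou, Explicit formula for Witten--Kontsevich tau-function, arXiv:1306.5429; Emergent geometry
and mirror symmetry of a point, arXiv:1507.01679.
\bibitem{BY} F. Balogh, D. Yang, Geometric interpretation of Zhou's explicit formula for the Witten--Kontsevich
tau function, arXiv:1412.4419.
\bibitem{Mac} I. G. Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed., Oxford (1995).
\bibitem{FS} P. Flajolet, R. Sedgewick, Analytic Combinatorics, Cambridge (2009).
\bibitem{MZ} Yu. Manin, P. Zograf, Invertible cohomological field theories and Weil--Petersson volumes,
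Ann. Inst. Fourier 50 (2000).
\bibitem{Eyn14} B. Eynard, Invariants of spectral curves and intersection theory of moduli spaces of complex
curves, Commun. Number Theory Phys. 8 (2014).
\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin, L. Spitz, Identification of the Givental formula with
the spectral curve topological recursion procedure, Commun. Math. Phys. 328 (2014).
\bibitem{Fay} J. Fay, Theta Functions on Riemann Surfaces, Lecture Notes in Math. 352, Springer (1973).
\bibitem{BS} T. Bridgeland, I. Smith, Quadratic differentials as stability conditions, Publ. Math. IH\'ES 121 (2015).
\end{thebibliography}
\end{document}
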